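# Entropy-optimal graphons are step functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the optimal graphons are step functions in every exponential random graph model, in every upper and lower tail problem for a subgraph density in dense $G(n,p)$, and at every point of every phase of a model with finitely many density constraints. The proof starts from a vertex-stretching deformation similar to one used by Král', Lovász, Noel and Sosnovec. This gives a kernel inequality, which we show by complex analysis can hold only when there are finitely many vertex types.

## 1. Introduction

A *graphon* is a symmetric measurable function $W:[0,1]^2\to[0,1]$. Write $t(H,W)$ for the homomorphism density of a finite simple graph $H$, and put
$$S(W)=\iint h(W),\qquad h(u)=-u\log u-(1-u)\log(1-u).$$
We call $W$ a *step graphon* (also called multipodal, or a stochastic block model) if $[0,1]$ has a partition into finitely many measurable blocks such that $W$ is a.e. constant on each product of two blocks.

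Dense random graphs are described by the optimizers of three variational problems.

* **(E) Exponential random graphs** [CD]. Maximize $\sum_i\beta_i t(H_i,W)+\frac12S(W)$. The maximum is the free energy $\psi(\beta)$.
* **(T) Tails in $G(n,p)$** [CV]. Minimize $I_p(W)=-S(W)-t(K_2,W)\log\frac p{1-p}-\log(1-p)$ subject to $t(H,W)\ge r$, or subject to $t(H,W)\le r$.
* **(C) Hard constraints** [RRS, KRRS1]. Maximize $S(W)$ subject to $\tau(W)=a\in\mathbb R^m$, where each coordinate of $\tau$ is a finite linear combination of densities. The maximum is $s(a)$. A *phase* is a connected open set on which $s$ is analytic.

The *multipodality problem* asks whether the optimizers are step graphons. It arose from simulations of Radin, Ren and Sadun [RRS], and Radin [R] lists it as a basic open problem. DiCarlo and Sadun [DS] record it as open even for the phases of the edge–triangle model.

### Previous results

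For (C), Kenyon, Radin, Ren and Sadun proved multipodality for edge and $k$-star constraints [KRRS1]. They also treated edge and $H$ constraints just above the Erdős–Rényi curve, for all but finitely many edge densities [KRRS2]. Further regions of the edge–triangle model are treated in [NRS, RS].

A preprint of Alvarado, Ramon and Wang [ARW] announces multipodality for almost all non-extremal values of analytically independent constraints. By the authors' description, its last step requires step solutions to be isolated. An almost-everywhere statement does not reach any prescribed parameter value, and we do not use it.

For (E), the maximizers are constant when the non-edge coefficients are nonnegative or small [CD]. In general, Eldan and Gross [EG] approximate the model by mixtures of block models, with a number of blocks that depends on the accuracy.

For (T), Lubetzky and Zhao [LZ] determined when the upper tail minimizer is constant for regular $H$, and asked whether it otherwise has two blocks. Lim, Im, Kim, Nam and Yang [LIKNY] confirmed this near the phase boundary, away from one exceptional point, and along a curve approaching that point. Huang and Li [HL] solved the $p\to0$ limit of the lower tail problem for triangles.

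### New results

Fix graphs $H_1,\dots,H_m$ and $C\ge0$. Borrowing a term from optimization, call $W$ *$C$-calm* if
$$S(U)\le S(W)+C\sum_{i}|t(H_i,U)-t(H_i,W)|\quad\text{for every graphon }U.\tag{1}$$

**Theorem 1.** There are $k_0$ and $\delta>0$, depending only on $H_1,\dots,H_m$ and $C$, such that every $C$-calm graphon is a step graphon with at most $k_0$ blocks and values in $[\delta,1-\delta]$.

**Theorem 2.** For all $H_1,\dots,H_m$ and all $\beta\in\mathbb R^m$, every maximizer in (E) is a step graphon. The number of blocks is bounded on bounded sets of $\beta$. The free energy is real-analytic outside a closed null set.

**Theorem 3.** For every $H$ with an edge and all $p,r\in(0,1)$, every minimizer in (T), for either tail, is a step graphon. For fixed $p$, the minimum is real-analytic in $r$ outside a discrete subset of $(0,1)$.

**Theorem 4.** In problem (C):

(a) If $s(a')\le s(a)+O(|a'-a|)$ as $a'\to a$, then every maximizer at $a$ is a step graphon. In particular, this holds at every point of every phase.

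(b) Suppose $\tau_i=t(H_i,\cdot)$ and the polynomials $\chi_i(\theta)=\sum_{v\in V(H_i)}(1-\theta^{\deg v})$ are linearly independent, as for edges and triangles. Then (a) applies at almost every feasible $a$.

(c) There are a linear combination $\tau$ of densities and an interior point of its range at which no maximizer is a step graphon.

Part (c) shows that the hypothesis in (a) cannot be replaced by interiority. We do not decide the remaining null set of constraints in the edge–triangle model. Our bound $k_0$ is ineffective, so we also do not decide whether two blocks suffice in (T).

### Method and tools

To show that forcing families must contain large graphs, Král', Lovász, Noel and Sosnovec [KLNS, §4] stretch the measure on the vertices of a graphon. Finitely many densities impose only finitely many conditions on the stretching, and they use the remaining freedom to enlarge a clique.

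We use a similar stretching to test the entropy to second order. Write $W=\sigma(F)$, where $\sigma(t)=e^t/(1+e^t)$. We obtain an upper bound on the kernel $\log(1+e^F)$. This bound prevents $1+e^F$ from vanishing on a complexification of the vertex space. There $-e^F$ omits the values $0$ and $1$, which leads to finiteness.

Inner products are linear in the first variable. For Hermitian kernels, $K\preceq K'$ means that all finite principal submatrices of $K'-K$ are positive semidefinite. The unit disc is $\mathbb D$. We use the basic theory of reduced complex spaces [Ch] and three classical theorems.

* **(L) Landau's inequality** [H]. If $a:\mathbb D\to\mathbb C\setminus\{0,1\}$ is holomorphic, then $|a'(0)|\le2|a(0)|(|\log|a(0)||+C_0)$, where $C_0$ is an absolute constant.
* **(K)** [K, §3.1]. The Kobayashi pseudodistance of a connected complex space is finite and continuous. Holomorphic maps do not increase it. On a hyperbolic Riemann surface it is the complete hyperbolic distance.
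* **(A) Ax's theorem** [A]. If $d\ge1$ and $u_1,\dots,u_d$ are holomorphic on $\mathbb D$ and linearly independent over $\mathbb Q$ modulo constants, then $\mathbb C(u_1,\dots,u_d,e^{u_1},\dots,e^{u_d})$ has transcendence degree at least $d+1$ over $\mathbb C$.

## 2. Stretching the vertex measure

A graphon on any standard probability space $(X,\mu)$ can be pulled back to $[0,1]$. So we allow such graphons in (1).

Put $w_x=W(x,\cdot)$ and $D=\max_i|V(H_i)|$. Using complex $L^2$ spaces, define
$$\mathcal H_0=\bigoplus_{k=0}^D L^2(\mu^k),\qquad q(w)=(1,w,w^{\otimes2},\dots,w^{\otimes D}).$$
Let $H$ be one of the $H_i$. For distinct vertices $a,a'$ of $H$, let $T_{aa'}(x,y)$ be the integral of $\prod_{ij\in E(H)\setminus\{aa'\}}W(x_i,x_j)$ over all variables except $x_a=x$ and $x_{a'}=y$. Let $F_H$ be half the sum of $T_{aa'}$ over ordered adjacent pairs, and $G_H$ half the sum over ordered nonadjacent pairs.

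Both $F_H$ and $G_H$ have the form
$$\langle Bq(w_x),q(w_y)\rangle,\qquad B\text{ bounded, self-adjoint and real}.\tag{2}$$
Indeed, let $N,N'$ be the sets of neighbours of $a,a'$ in $H-a-a'$. The form
$$(f,g)\mapsto\int f(x_N)\overline{g(x_{N'})}\prod_{ij\in E(H-a-a')}W(x_i,x_j)$$
is bounded by Cauchy–Schwarz. Its value on the tensor powers of $w_x$ and $w_y$ is $T_{aa'}(x,y)$. Exchanging $a$ and $a'$ gives the adjoint form.

From now on $W$ is $C$-calm. The first lemma is the usual Euler–Lagrange equation (compare [CD, KRRS1]).

**Lemma 5.** We have $W=\sigma(F)$ a.e., where $F=\sum_i\beta_iF_{H_i}$ and $|\beta_i|\le C$.

*Proof.* Let $N$ be the set where $W\in\{0,1\}$. Moving $W$ towards $1/2$ by $\varepsilon$ on $N$ gains entropy $|N|h(\varepsilon)$ and changes densities by $O(\varepsilon)$. So (1) gives $|N|=0$.

Consider the vector space of bounded symmetric $U$ supported on $\{\eta\le W\le1-\eta\}$ for some $\eta>0$. Applying (1) to $W\pm\varepsilon U$ gives
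$$\Big|\iint h'(W)U\Big|\le C\sum_i\Big|\iint F_{H_i}U\Big|.$$
By Hahn–Banach there are $\beta_i\in[-C,C]$ with $-\iint h'(W)U=\sum_i\beta_i\iint F_{H_i}U$ for all such $U$. Since $-h'=\sigma^{-1}$, the lemma follows. ∎

As $|F|\le C\sum_i|E(H_i)|$, this gives the constant $\delta$ in Theorem 1.

By (2), $F(x,y)=\langle A_0q(w_x),q(w_y)\rangle$ for a bounded self-adjoint $A_0$. The linear map $u\mapsto\big(y\mapsto\langle A_0u,q(w_y)\rangle\big)$ from $\mathcal H_0$ to $L^2$ is Hilbert–Schmidt. Hence almost all rows $w_x=\sigma(F(x,\cdot))$ lie in one compact subset of $L^2$.

Let $\mu$ be the law of $w_x$, and let $X$ be its support. Then $\sigma(\langle A_0q(w),q(w')\rangle)$ is a continuous graphon on $X$ whose pullback is $W$. Its row at $w\in X$ pulls back to $w$. This holds for $\mu$-almost every $w$, and hence for all $w$ by continuity.

We may therefore assume that **$X$ is a compact metric space, $\mu$ has full support, $W$ is continuous, and distinct points have distinct rows.** All the notation above now refers to this model, and Lemma 5 holds everywhere on $X\times X$. Our main task is to show that $X$ is finite.

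**Lemma 6.** There are $c>0$ and real functions $e_1,\dots,e_k\in C(X)$ such that
$$\log(1+e^{F(x,y)})\preceq c^2\Big(\langle q(w_x),q(w_y)\rangle+\sum_je_j(x)e_j(y)\Big).$$

*Proof.* Put $L=\log(1+e^F)=-\log(1-W)$ and $Q(x,y)=\langle q(w_x),q(w_y)\rangle$. For a kernel $K$ write $K[\phi]=\iint K(x,y)\phi(x)\phi(y)$.

For real $\phi\in C(X)$ with $\int\phi=0$, and small $|\varepsilon|$, consider the graphon
$$W_\varepsilon(x,y)=W(x,y)\big(1-\varepsilon^2\phi(x)\phi(y)\big)\quad\text{on}\quad\big(X,(1+\varepsilon\phi)\mu\big).$$
In the expansion of a density, the factor multiplying $W$ cancels the second-order terms coming from adjacent pairs of vertices. Also $h(u)-uh'(u)=-\log(1-u)$. Therefore
$$t(H,W_\varepsilon)=t(H,W)+\varepsilon\int d_H\phi+\varepsilon^2G_H[\phi]+O(\varepsilon^3),$$
$$S(W_\varepsilon)=S(W)+2\varepsilon\iint h(W(x,y))\phi(x)+\varepsilon^2L[\phi]+O(\varepsilon^3).$$
Here $d_H\in C(X)$ is the sum of the densities of $H$ rooted at each of its vertices.

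Suppose $\phi$ is orthogonal to $1,d_{H_1},\dots,d_{H_m}$. Add the inequalities (1) for $W_\varepsilon$ and $W_{-\varepsilon}$, and use (2). This gives
$$L[\phi]\le C\sum_i|G_{H_i}[\phi]|\le c_1Q[\phi],$$
with $c_1$ independent of $\phi$.

Let $\Pi$ be the orthogonal projection onto the span of $1,d_{H_1},\dots,d_{H_m}$, and view $K=L-c_1Q$ as an operator. We have shown that $(1-\Pi)K(1-\Pi)\le0$. Hence $K\le\Pi K+K\Pi-\Pi K\Pi$. The right side is self-adjoint of finite rank, with range in $C(X)$. Its spectral decomposition gives $K\le\sum_je_j\otimes e_j$. By continuity and full support, this operator inequality is also an inequality of kernels. ∎

Put $\mathcal H=\mathcal H_0\oplus\mathbb C^k$ and $A=c^{-2}A_0\oplus0$, increasing $c$ so that $\|A\|\le1$. Identify $X$ with a compact subset of $\mathcal H$ by $x\mapsto c\,(q(w_x),e(x))$. For $u,v\in\mathcal H$ write
$$F(u,v)=\langle Au,v\rangle,\qquad R(u,v)=\langle u,v\rangle.$$
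This agrees with the earlier $F$ on $X\times X$.

Call $Z\subset\mathcal H$ *stable* if there is a Hermitian kernel $\ell$ on $Z$ with $e^\ell=1+e^F$ and $\ell\preceq R$. Lemma 6 says that $X$ is stable.

## 3. Complex-analytic lemmas

### Complexification

Let $\widehat Z$ be the common zero set of all entire functions on $\mathcal H$ that vanish on $Z$. The next lemma exponentiates kernels, in the spirit of Schoenberg and Calabi.

**Lemma 7.** If $Z$ is stable, there is a Hermitian kernel $\Lambda\preceq R$ on all of $\mathcal H$ with
$$e^\Lambda=1+e^F\quad\text{on }\widehat Z\times\widehat Z.$$
It is holomorphic in the first variable and Lipschitz on bounded sets. In particular, $\widehat Z$ is stable.

*Proof.* On $Z$ put $P=2R-\ell$. Then $P\succeq0$ and $P+F=(R-\ell)+(R+F)\succeq0$. By Schur's product theorem, $e^{P+F}\succeq0$ and $e^P\succeq P$. Since $e^P+e^{P+F}=e^{2R}$, we obtain
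$$0\preceq R-\ell\preceq P\preceq e^P\preceq e^{2R}.$$

The map $\mathbf e(u)=\bigoplus_{n\ge0}\sqrt{2^n/n!}\,u^{\otimes n}$ is entire and Lipschitz on bounded sets, and $\langle\mathbf e(u),\mathbf e(v)\rangle=e^{2R(u,v)}$. By the last display, $R-\ell$ defines a bounded positive form on the span of $\mathbf e(Z)$. So there is an operator $0\le T\le1$ with $(R-\ell)(u,v)=\langle T\mathbf e(u),\mathbf e(v)\rangle$ for $u,v\in Z$. Set
$$\Lambda(u,v)=R(u,v)-\langle T\mathbf e(u),\mathbf e(v)\rangle.$$
For $v\in Z$, the entire function $e^{\Lambda(\cdot,v)}-1-e^{F(\cdot,v)}$ vanishes on $Z$, hence on $\widehat Z$. By Hermitian symmetry, the same argument now applies to every $v\in\widehat Z$. ∎

Thus $\sigma(F)=1-e^{-\Lambda}$ has no poles on $\widehat Z\times\widehat Z$.

**Lemma 8.** Let $Z$ be stable and $Y\subset Z$ nonempty and compact. Let $E=C(Y)\times\mathbb C^M$, and let $p:E\to\mathcal H$ be a continuous polynomial map. Put
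$$\Gamma=\{(b,\xi)\in E:\ p(b,\xi)\in\widehat Z,\ \ b=\sigma(F(p(b,\xi),\cdot))|_Y\}.$$
Then closed bounded subsets of $\Gamma$ are compact. Locally, $\Gamma$ is an analytic subset of a finite-dimensional complex submanifold of $E$, so it is a reduced complex space.

*Proof.* The map $\Theta(b,\xi)=\big(1-e^{-\Lambda(p(b,\xi),\cdot)}|_Y,\ \xi\big)$ is entire. By Arzelà–Ascoli it sends bounded sets to relatively compact sets. The set $\Gamma$ is closed and consists of fixed points of $\Theta$, which proves the first claim.

At $\gamma\in\Gamma$ the derivative $D\Theta$ is compact, so $I-D\Theta$ is Fredholm. Let $\Pi$ be a bounded projection onto its range. By the implicit function theorem, $\{u:\Pi(u-\Theta(u))=0\}$ is a finite-dimensional complex manifold near $\gamma$. Inside it, $\Gamma$ is the common zero set of a family of holomorphic functions, and hence is analytic. ∎

### Massive domains

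Let $\Sigma$ be a connected noncompact Riemann surface. Following the terminology of potential theory, call a connected open set $\Omega\subset\Sigma$ *massive* if some bounded continuous subharmonic function $u\ge0$ on $\Sigma$ vanishes outside $\Omega$ and is not identically zero. The surface $\Sigma$ itself is massive.

**Lemma 9.** Let $\Omega$ be massive.

(a) $\Omega$ is not relatively compact.

(b) If $g\not\equiv0$ is bounded and holomorphic on $\Omega$, then $|g|$ is bounded away from zero on some massive $\Omega'\subset\Omega$.

(c) Let $f$ be a bounded holomorphic map from $\Omega$ to a Hilbert space, and let $\varepsilon>0$. There are $z_0\in\Omega$ and a massive $\Omega'\subset\Omega$ on which $\|f-f(z_0)\|<\varepsilon$.

*Proof.* Part (a) is the maximum principle.

Normalize $\sup u=1$. Suppose $\varphi:\Omega\to[-\infty,0]$ is continuous and subharmonic, and $u+\varphi$ is positive somewhere. Then each component $\Omega'$ of $\{u+\varphi>0\}$ is massive. Indeed, $(u+\varphi)1_{\Omega'}$ lies between $0$ and $u$, is continuous on $\Sigma$, and satisfies the local sub-mean-value inequality.

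For (b), assume $|g|\le1$ and take $\varphi=\eta\log|g|$ with $\eta>0$ small. Then $|g|>e^{-1/\eta}$ on $\Omega'$.

For (c), we may assume $\|f\|\le1/4$ and $\varepsilon\le1/2$. Let $\kappa=\sup_\Omega(u+\|f\|^2)\ge1$, and choose $z_0$ where $u+\|f\|^2>\kappa-\varepsilon^2$. The function
$$\varphi=\|f\|^2-\|f-f(z_0)\|^2-\kappa+\varepsilon^2$$
is harmonic and negative, and $(u+\varphi)(z_0)>0$. Wherever $u+\varphi>0$ we have $\|f-f(z_0)\|^2<\varepsilon^2$. ∎

Let $\mathcal C=\{(f,l)\in\mathbb C^2:e^l=1+e^f\}$. The map $(f,l)\mapsto-e^f$ makes $\mathcal C$ a connected covering of $\mathbb C\setminus\{0,1\}$. So $\mathcal C$ is a hyperbolic Riemann surface. It is closed in $\mathbb C^2$, so a subset is hyperbolically bounded exactly when it is bounded in $\mathbb C^2$.

**Lemma 10.** Let $V$ be a connected reduced complex space. Let $(f,l):\Sigma\times V\to\mathcal C$ be continuous, holomorphic in the first variable and antiholomorphic in the second. Suppose $f(z,\cdot)$ is nonconstant for some $z$. Then every massive domain contains a massive domain $\Omega$ such that $f$ and $l$ are bounded on $\Omega\times K$ for every compact $K\subset V$.

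*Proof.* For some $z$, the differential of $f(z,\cdot)$ is nonzero at a regular point $y_0$ of $V$. So there is an antiholomorphic disc $\gamma:\mathbb D\to V$ with $\gamma(0)=y_0$ such that $a(z,t)=-e^{f(z,\gamma(t))}$ satisfies $a_1(z):=\partial_ta(z,0)\not\equiv0$. Put $a_0(z)=a(z,0)$ and
$$g=\frac{a_1^3}{a_0^2(1-a_0)^2}.$$
Apply (L) to $a(z,\cdot)$ and to $1-a(z,\cdot)$. It follows that $|g|$ is at most a continuous function of $a_0\in\mathbb C\setminus\{0,1\}$ that tends to zero at $0$, $1$ and $\infty$.

In particular, $g$ is bounded. By Lemma 9(b), $|g|$ is bounded away from zero on a massive subdomain. There $a_0$ is bounded, so $\operatorname{Re}f(\cdot,y_0)$ and $\operatorname{Re}l(\cdot,y_0)$ are at most $c'-1$ for some constant $c'$.

Apply Lemma 9(b) again, to $(c'-f(\cdot,y_0))^{-1}(c'-l(\cdot,y_0))^{-1}$. We obtain a massive $\Omega$ on which $f(\cdot,y_0)$ and $l(\cdot,y_0)$ are bounded.

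Finally, apply (K) to the holomorphic maps $y\mapsto\overline{(f,l)(z,y)}$. The hyperbolic distance between their values at $y$ and at $y_0$ is bounded, uniformly in $z$ and in $y\in K$. ∎

## 4. A rigidity theorem

Let $V_1,\dots,V_n$ be connected reduced complex spaces, each regarded as a subset of $\mathcal H$ through an injective holomorphic map. Put $V=\bigcup_jV_j$. Let $Y=\bigcup_jY_j$ be nonempty, with each $Y_j$ compact in $V_j$.

**Proposition 11.** Let $v:\mathbb D\to\mathcal H$ be holomorphic and suppose that:

(i) $V\cup v(\mathbb D)$ is stable.

(ii) For each $j$, the function $F(v(z),\cdot)$ is nonconstant on $V_j$ for some $z$.

(iii) With $b(z)=\sigma(F(v(z),\cdot))|_Y\in C(Y)$, we have
$$v=p_0(b)+\sum_{i=1}^M\xi_i\,p_i(b)\tag{3}$$
for some $M\ge0$, holomorphic functions $\xi_i$, and continuous polynomial maps $p_i:C(Y)\to\mathcal H$.

Then $b$ is constant.

*Proof.* Take a counterexample with $M$ minimal. We will construct one with smaller $M$.

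**Step 1: a proper curve.** Apply Lemmas 7 and 8 with $Z=V\cup v(\mathbb D)$ and $p(b,\xi)=p_0(b)+\sum_i\xi_ip_i(b)$. The holomorphic disc $(b,\xi)$ lies in an irreducible component $\Gamma'$ of $\Gamma$.

There are $y_*\in Y$ and $y_j,y_j'\in V_j$ such that, on $\Gamma'$, the function $b(y_*)$ is nonconstant and none of the functions $F(p,y_j)-F(p,y_j')$ vanishes identically. Choose a regular point of $\Gamma'$ where these differences and the differential of $b(y_*)$ are all nonzero.

Complete $b(y_*)$ to local coordinates at this point using continuous linear functionals on $E$. Fix the values of these additional functionals. The irreducible component of the resulting slice through our point is a closed irreducible curve in $\Gamma$. Let $\Sigma$ be its normalization.

We now have a proper holomorphic map $(b,\xi):\Sigma\to\Gamma$. From here on, $v$ denotes $p(b,\xi):\Sigma\to\widehat Z$. Conditions (ii) and (iii) hold on $\Sigma$, and $b$ is nonconstant. In particular, $\Sigma$ is noncompact. By Lemmas 8 and 9(a),
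$$(b,\xi)\text{ is unbounded on every massive domain.}\tag{4}$$

Let $\mathcal H_1$ be the closed span of $V\cup v(\Sigma)$. Compose each $p_i$ with the orthogonal projection onto $\mathcal H_1$. This preserves (3) on $\Sigma$, so we may assume that the $p_i$ take values in $\mathcal H_1$.

**Step 2: a domain where $b$ is bounded.** Apply Lemma 10 successively to $(F,\Lambda)(v(z),y)$ on each $\Sigma\times V_j$. Then apply it to $(F,\Lambda)(v(z),v(z'))$ on $\Sigma\times\Sigma$. If $F(v(z),v(z'))$ is independent of $z'$, this last application is unnecessary: by Hermitian symmetry and continuity, both kernels are then constant.

We obtain a massive $\Omega$ on which $F(v(\cdot),y)$ and $\Lambda(v(\cdot),y)$ are bounded for each $y\in V\cup v(\Sigma)$. The bounds are uniform for $y\in Y$. Hence $b=1-e^{-\Lambda(v,\cdot)}|_Y$ and all the $p_i(b)$ are bounded on $\Omega$.

**Step 3: a bounded substitute for $v$.** A *relation* on a massive domain is an identity $c_0+\sum_ic_i\xi_i=0$ whose coefficients are bounded and holomorphic there. Consider the rank, over the field of meromorphic functions, of the set of vectors $(c_1,\dots,c_M)$ arising from relations. This rank cannot decrease on passing to a massive subdomain. Shrink $\Omega$ so that it attains its largest possible value $k$.

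Apply Lemma 9(b) to a nonzero $k\times k$ minor. After shrinking $\Omega$ again and renumbering, Cramer's rule gives
$$\xi_i=d_{i0}+\sum_{j>k}d_{ij}\xi_j\qquad(1\le i\le k),\tag{5}$$
with all $d_{ij}$ bounded and holomorphic on $\Omega$. By (4) we have $k<M$. (For $M=0$ this is already a contradiction.) Define
$$\tilde v=p_0(b)+\sum_{i\le k}d_{i0}\,p_i(b).$$
This is a bounded holomorphic map $\Omega\to\mathcal H_1$ with the following property.

> $(\ast)$ If $\eta\in\mathcal H$ and $\langle v,\eta\rangle$ is bounded on a massive $\Omega'\subset\Omega$, then $\langle\tilde v,\eta\rangle=\langle v,\eta\rangle$ on $\Omega'$.

Indeed, $c_0=\langle p_0(b)-v,\eta\rangle$ and $c_i=\langle p_i(b),\eta\rangle$ form a relation on $\Omega'$. Substituting (5) gives a relation involving only $\xi_{k+1},\dots,\xi_M$. By the maximality of $k$, their coefficients vanish. So the constant term vanishes too, and this term is $\langle\tilde v-v,\eta\rangle$.

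Take $\eta=Ay$ in $(\ast)$. We get $F(\tilde v(z),y)=F(v(z),y)$ for $y\in V\cup v(\Sigma)$, and hence for all $y\in\mathcal H_1$. Using this in each variable, we have for $z,z'\in\Omega$ and $y\in V$:
$$F(\tilde v(z),y)=F(v(z),y),\qquad F(\tilde v(z),\tilde v(z'))=F(v(z),v(z')).\tag{6}$$

**Step 4: a bounded factorization of $\Lambda$.** Choose $\varepsilon>0$ with $\varepsilon(1+\sup_\Omega\|\tilde v\|^2)\le1$. By Lemma 9(c), there are a massive $\Omega'\subset\Omega$ and $v_0\in\tilde v(\Omega)$ with $\|\tilde v-v_0\|<\varepsilon$ on $\Omega'$. The holomorphic maps
$$\kappa=\big(\varepsilon^{-1/2}A(\tilde v-v_0),\ \varepsilon^{1/2}A\tilde v\big),\qquad \kappa'=\big(\varepsilon^{1/2}v_0,\ \varepsilon^{-1/2}(\tilde v-v_0)\big)$$
have norm at most $1$ on $\Omega'$. With $F_0=F(v_0,v_0)\in\mathbb R$, equation (6) gives
$$F(v(z),v(z'))=F_0+\langle\kappa(z),\kappa'(z')\rangle.$$

The series $\log(1+e^{F_0+t})=\sum_n\gamma_nt^n$ has real coefficients and radius of convergence at least $\pi$, so $\sum_n|\gamma_n|<\infty$. On the connected set $\Omega'\times\Omega'$, the function $\Lambda(v(z),v(z'))$ is a continuous logarithm of $1+e^F$ that is real on the diagonal. Therefore
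$$\Lambda(v(z),v(z'))=\sum_n\gamma_n\langle\kappa(z),\kappa'(z')\rangle^n=\langle\lambda(z),\lambda'(z')\rangle,$$
where
$$\lambda=\bigoplus_n\operatorname{sgn}(\gamma_n)|\gamma_n|^{1/2}\kappa^{\otimes n},\qquad\lambda'=\bigoplus_n|\gamma_n|^{1/2}\kappa'^{\otimes n}$$
are bounded on $\Omega'$.

**Step 5: the substitute is stable.** Fix $y_1,\dots,y_N\in V$. The map
$$\Phi(z)=\big(\lambda(z),\lambda'(z),(\Lambda(v(z),y_i))_{i\le N}\big)$$
takes values in a Hilbert space and is bounded on $\Omega'$. Let $\mathcal N$ be the closed span of the vectors $(v(z),\Phi(z))$, $z\in\Omega'$.

If $(\eta,\zeta)\perp\mathcal N$, then $\langle v,\eta\rangle=-\langle\Phi,\zeta\rangle$ is bounded on $\Omega'$. By $(\ast)$, the vector $(\eta,\zeta)$ is also orthogonal to every $(\tilde v(z),\Phi(z))$. Hence
$$(\tilde v(z),\Phi(z))\in\mathcal N\qquad(z\in\Omega').$$

For every $(u,f,f',(t_i))\in\mathcal N$ and $a\in\mathbb C^N$ we have
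$$\langle f,f'\rangle+2\operatorname{Re}\sum_i\bar a_it_i+\sum_{i,j}a_i\bar a_j\Lambda(y_i,y_j)\le\Big\|u+\sum_ia_iy_i\Big\|^2.$$
For finite linear combinations of the vectors $(v(z),\Phi(z))$, this is the inequality $\Lambda\preceq R$. It extends to $\mathcal N$ by continuity.

Apply it to linear combinations of the vectors $(\tilde v(z),\Phi(z))$. On the index set $V\sqcup\Omega'$, it shows that the kernel $\Lambda$ of the old vectors $y,v(z)$ is dominated by the Gram kernel of the new vectors $y,\tilde v(z)$. By (6), its exponential equals $1+e^F$ for the new vectors. Choosing one index for each new vector, we conclude that $V\cup\tilde v(\Omega')$ is stable.

Restrict $\tilde v$ to a coordinate disc in $\Omega'$. By (6), its associated map is still $b$. By the identity theorem, $b$ is nonconstant on this disc and (ii) holds there. Condition (iii) holds with $k<M$ parameters, contradicting minimality. ∎

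## 5. Proof of Theorem 1

**Lemma 12.** Let $u_1,\dots,u_n$ be holomorphic on $\mathbb D$ and avoid the poles of $\sigma$. If each $u_j$ is a polynomial in $\sigma(u_1),\dots,\sigma(u_n)$, then all the $u_j$ are constant.

*Proof.* Renumber so that $u_1,\dots,u_d$ is a maximal subfamily linearly independent over $\mathbb Q$ modulo constants. Every $e^{u_j}$ is algebraic over $\mathbb C(e^{u_1},\dots,e^{u_d})$. By hypothesis, so is every $u_j$. This contradicts (A) unless $d=0$. ∎

### Finiteness

Apply Lemma 8 with $Z=Y=X$ and the injective polynomial map $p(w,\xi)=c\,(q(w),\xi)$. Call the resulting complex space $\Gamma_0$. It contains the compact set $\{(w_x,e(x)):x\in X\}$. Through $p$ we regard $X\subset\Gamma_0\subset\widehat X$.

Only finitely many connected components $V_1,\dots,V_N$ of $\Gamma_0$ meet $X$. It suffices to show that $w$ is constant along every holomorphic disc in $\Gamma_0$. Then $w$ is constant on each $V_j$, so $W$ has finitely many rows and $X$ is finite.

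Let $(w,\xi):\mathbb D\to\Gamma_0$ be such a disc, and put $v=p(w,\xi)$. Call $V_j$ *flat* if $F(v(z),\cdot)$ is constant on $V_j$ for every $z$. Let $Y$ be the part of $X$ in the non-flat components. The sets $X\cap V_j$ are open and closed in $X$, and
$$w(z)=b(z)+\sum_{V_j\text{ flat}}\sigma(u_j(z))\,1_{X\cap V_j}.$$
Here $b(z)=w(z)|_Y$ is extended by zero, and $u_j(z)=F(v(z),y_j)$ for a chosen $y_j\in X\cap V_j$.

Expanding $q(w)$ puts $v$ in the form (3). The parameters are the coordinates of $\xi$ and finitely many monomials in the $\sigma(u_j)$. Since $\widehat X$ is stable, Proposition 11 applies to the non-flat components, if there are any. Thus $b$ is constant.

Now $u_j=\langle A_0q(w),q(w_{y_j})\rangle$ does not involve $\xi$. So it is a polynomial, with constant coefficients, in the functions $\sigma(u_i)$. By Lemma 12 every $u_j$ is constant, and hence so is $w$. Thus every calm graphon is a step graphon.

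### The uniform bound

This adapts the zero-counting argument used for stars in [KRRS1]. Suppose that $W_n$ are $C$-calm graphons on $[0,1]$ whose minimal numbers of blocks tend to infinity. Pass to a subsequence and relabel so that $W_n\to W$ in cut norm [Lo] and the multipliers of Lemma 5 converge to some $\beta$.

Densities are continuous and $S$ is upper semicontinuous [CV]. So $W$ is $C$-calm, and hence a step graphon. Taking $U=W$ in (1) for $W_n$ gives $\liminf S(W_n)\ge S(W)$. Since $h''\le-4$,
$$S(W_n)\le S(W)+\iint h'(W)(W_n-W)-2\|W_n-W\|_2^2.$$
The integral tends to zero, so $W_n\to W$ in $L^2$.

For $w\in L^2$ let $\mathcal F_n(w)(y)=\langle A_0^{(n)}q(w),q(W_n(y,\cdot))\rangle$, where $A_0^{(n)}$ is the operator built from $W_n$ in §2. Define $\mathcal F$ in the same way from $W$ and $\beta$. These are polynomial maps $L^2\to L^\infty$, uniformly bounded on bounded sets and real on real functions. By the integral formula for (2) and Cauchy–Schwarz, $\|\mathcal F_n(w)-\mathcal F(w)\|_2\to0$ uniformly on bounded sets.

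Hence, on a fixed complex $\varepsilon$-neighbourhood of the real unit ball of $L^2$, the maps $\Theta_n=\sigma\circ\mathcal F_n$ are holomorphic and converge uniformly to $\Theta=\sigma\circ\mathcal F$. The rows of $W_n$ are real fixed points of $\Theta_n$.

The map $\Theta$ takes values in the finite-dimensional space $E_0$ of functions constant on the blocks of $W$. By Lemma 12 its complex fixed points are isolated. So it has finitely many real fixed points, and for large $n$ all rows of $W_n$ lie arbitrarily close to them.

Near such a fixed point $w_*$, write $w=w'+w''\in E_0\oplus E_0^\perp$. The $E_0^\perp$-component of $\Theta_n$ tends to zero together with its derivative. By the contraction principle, that component of the equation $w=\Theta_n(w)$ has a unique small solution $w''=g_n(w')$. The maps $g_n$ are holomorphic and tend to zero.

What remains is a holomorphic system on a ball in $E_0$ that converges uniformly to $w'=\Theta(w')$. By Rouché's theorem in several variables [Ch], its number of solutions near $w_*$ is at most the multiplicity of $w_*$. So the number of distinct rows of $W_n$ is bounded, a contradiction. ∎

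## 6. The three variational problems

**Proof of Theorem 2.** A maximizer is $C$-calm with $C=2\max_i|\beta_i|$, so Theorem 1 applies.

On a closed ball of parameters, $\psi$ is therefore the maximum of a real-analytic function over a fixed compact polytope of block sizes and block values. So it is definable in the o-minimal structure $\mathbb R_{\rm an}$. A function definable there is analytic outside finitely many lower-dimensional cells [DM]. ∎

**Proof of Theorem 3.** Delete isolated vertices of $H$, and let $n=|V(H)|$. Given a graphon $U$ with $t=t(H,U)$, shrink it to measure $1-\varepsilon$ and add a new block of measure $\varepsilon$. Give all pairs meeting the new block the value $0$ for the lower tail, or $1$ for the upper tail. The result $U_\varepsilon$ satisfies $I_p(U_\varepsilon)\le I_p(U)+O(\varepsilon)$.

For the lower tail, $t(H,U_\varepsilon)=(1-\varepsilon)^nt$.

For the upper tail, let $f$ and $f_a$ be the integrands of $t(H,U)$ and $t(H-a,U)$. Then $f\le\prod_af_a^{1/(n-1)}$, so the Loomis–Whitney inequality gives $t^{n-1}\le\prod_at(H-a,U)$. Thus $t(H-a,U)\ge t^{1-1/n}$ for some vertex $a$. Conditioning on which vertices land in the new block gives
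$$t(H,U_\varepsilon)\ge t+\varepsilon(1-\varepsilon)^{n-1}(t^{1-1/n}-t).$$

In both cases, a small violation of the constraint can be repaired at a cost linear in the violation. Since $I_p$ is bounded, every minimizer $W$ satisfies
$$I_p(W)\le I_p(U)+C|t(H,U)-t(H,W)|\quad\text{for all }U,$$
with $C$ locally bounded in $(p,r)$. Hence $W$ is calm with respect to $K_2$ and $H$, and Theorem 1 applies.

As above, the minimum is definable in $\mathbb R_{\rm an}$ on each compact interval of $r$. So it is analytic there outside a finite set. ∎

**Proof of Theorem 4.** (a) Since $0\le s\le\log2$, the hypothesis gives $s(a')\le s(a)+C|a'-a|$ for all feasible $a'$. So every maximizer at $a$ is calm with respect to the graphs occurring in $\tau$.

(b) Choose $\theta_1,\dots,\theta_m\in(0,1)$ such that the matrix $(\chi_i(\theta_j))$ is invertible. Given $\varepsilon_j\ge0$, let $f=\prod_j\theta_j^{N_j}$, where the $N_j$ are independent Poisson variables with means $\varepsilon_j$. For a graphon $U$, define
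$$U'((x,\omega),(y,\omega'))=U(x,y)f(\omega)f(\omega').$$
Then
$$t(H_i,U')=t(H_i,U)\,e^{-\sum_j\chi_i(\theta_j)\varepsilon_j},\qquad S(U')\ge e^{-2\sum_j\varepsilon_j}S(U).$$

Parametrize the positive orthant by $a_i(y)=\exp(-\sum_j\chi_i(\theta_j)y_j)$. Let $\tilde s(y)=e^{2\sum_jy_j}s(a(y))$ if $a(y)$ is feasible, and $\tilde s(y)=-1$ otherwise. The last display shows that $\tilde s$ is nondecreasing in each coordinate. Such a function is differentiable almost everywhere [CC]. Hence (a) applies at almost every feasible point.

(c) The main theorem of [KLNS] states that, for every $\varepsilon>0$, every graphon occupies a $1-\varepsilon$ fraction of the vertices of some finitely forcible graphon. Apply it to $(x+y)/2$. We obtain a finitely forcible $W_0$ with positive entropy and infinite essential range.

Let $\Delta(U)=\sum_i(t(G_i,U)-t(G_i,W_0))^2$, for finitely many graphs $G_i$ whose densities force $W_0$. Choose $c\in(0,1/2)$ with $h(c)<S(W_0)$, and put
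$$\tau(U)=\Delta(U)\,\big(t(K_2,U)-c\big).$$
Products of densities are densities of disjoint unions, so $\tau$ is a linear combination of densities. It is negative at $U\equiv0$ and positive at $U\equiv1$. Hence $0$ is interior to its range.

If $\tau(U)=0$, then either $U$ is weakly isomorphic to $W_0$, or $U$ has edge density $c$. In the second case $S(U)\le h(c)<S(W_0)$. So every maximizer at $0$ is weakly isomorphic to $W_0$, and none is a step graphon. ∎

## References

[A] J. Ax, On Schanuel's conjectures, *Ann. of Math.* 93 (1971).

[ARW] J. Alvarado, J. Ramon, Y. Wang, Constrained multi-relational graphons with maximum entropy, arXiv:2607.22383.

[CC] Y. Chabrillac, J.-P. Crouzeix, Continuity and differentiability properties of monotone real functions of several real variables, *Math. Programming Study* 30 (1987).

[CD] S. Chatterjee, P. Diaconis, Estimating and understanding exponential random graph models, *Ann. Statist.* 41 (2013).

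[Ch] E. M. Chirka, *Complex Analytic Sets*, Kluwer, 1989.

[CV] S. Chatterjee, S. R. S. Varadhan, The large deviation principle for the Erdős–Rényi random graph, *European J. Combin.* 32 (2011).

[DM] L. van den Dries, C. Miller, Geometric categories and o-minimal structures, *Duke Math. J.* 84 (1996).

[DS] W. DiCarlo, L. Sadun, Tripodal structure in undersaturated random graphs, arXiv:2508.16797.

[EG] R. Eldan, R. Gross, Exponential random graphs behave like mixtures of stochastic block models, arXiv:1707.01227.

[H] J. A. Hempel, The Poincaré metric on the twice punctured plane and the theorems of Landau and Schottky, *J. London Math. Soc.* 20 (1979).

[HL] D. Huang, S. Li, The lower tail of triangle counts in sparse random graphs, arXiv:2610.32879.

[K] S. Kobayashi, *Hyperbolic Complex Spaces*, Springer, 1998.

[KLNS] D. Král', L. M. Lovász, J. A. Noel, J. Sosnovec, Finitely forcible graphons with an almost arbitrary structure, *Discrete Analysis* 2020:9.

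[KRRS1] R. Kenyon, C. Radin, K. Ren, L. Sadun, Multipodal structure and phase transitions in large constrained graphs, *J. Stat. Phys.* 168 (2017).

[KRRS2] R. Kenyon, C. Radin, K. Ren, L. Sadun, Bipodal structure in oversaturated random graphs, arXiv:1509.05370.

[LIKNY] S. Lim, S. Im, T. Kim, K. Nam, H. Yang, Bipodal optimizers in the upper-tail variational problem for regular subgraph densities, arXiv:2609.15222.

[Lo] L. Lovász, *Large Networks and Graph Limits*, AMS, 2012.

[LZ] E. Lubetzky, Y. Zhao, On replica symmetry of large deviations in random graphs, arXiv:1210.7013.

[NRS] J. Neeman, C. Radin, L. Sadun, Typical large graphs with given edge and triangle densities, arXiv:2110.14052; Existence of a symmetric bipodal phase in the edge-triangle model, *J. Phys. A* 57 (2024).

[R] C. Radin, Phases in large combinatorial systems, arXiv:1601.04787.

[RRS] C. Radin, K. Ren, L. Sadun, The asymptotics of large constrained graphs, *J. Phys. A* 47 (2014).

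[RS] C. Radin, L. Sadun, Emergence in graphs with near-extreme constraints, arXiv:2411.14556.
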